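\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}

\newcommand{\qq}{\mathbb{Q}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\End}{End}
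\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Unramified extensions with classical Galois groups]{Unramified extensions of quadratic number fields with classical Galois groups in every odd characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every odd prime power $q$, infinitely many groups in each of the series $SL_n(q)$, $SU_n(q)$, $Sp_n(q)$ and $\Omega_n^+(q)$ are Galois groups of everywhere unramified extensions of a positive proportion of all imaginary quadratic fields. The main difficulty is ramification at the defining characteristic. We overcome it by a $p$-adic construction, which we carry over to $\qq$ by convolving the Galois conjugates of an algebraic point of a Hurwitz space.
\end{abstract}

\maketitle

\section{Introduction and main results}

The unramified inverse Galois problem asks which finite groups are Galois groups of everywhere unramified extensions of number fields of small degree. Over $\qq$ only the trivial group occurs. In degree two, no restriction at all is expected; see \cite{KNS}, and \cite{Wo1} for quantitative predictions.

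\begin{conjecture}\label{conj}
Every finite group is the Galois group of an everywhere unramified extension of infinitely many quadratic fields.
\end{conjecture}

The conjecture holds for cyclic groups \cite{AC,Ya} and for symmetric and alternating groups \cite{Ya,Ke}. K\"onig \cite{Ko3} proved it for infinitely many of the double covers $2.A_n$. For quasisimple groups of Lie type, the literature contains to my knowledge only a short finite list. It includes $PSL_2(11)$, $PSL_3(3)$ and $PSp_6(2)$, due to K\"onig, Neftin and Sonn \cite{KNS}, and $SL_2(7)$, $SL_2(5)$ and $SL_2(9)$, due to K\"onig \cite{Ko1,Ko2,Ko3}. In \cite{Ko1} there are also realizations of $SL_2(p)$ for infinitely many $p$, but these are allowed to ramify at $p$.

We prove the conjecture for infinitely many linear, unitary, symplectic and orthogonal groups over every finite field of odd characteristic.

\begin{theorem}\label{thm:main}
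Let $q$ be an odd prime power, and let $(G_n)$ be one of the series
$$SL_n(q),\qquad SU_n(q),\qquad Sp_n(q),\qquad \Omega_n^+(q).$$
For infinitely many $n$ there is an odd squarefree integer $d_0$ with the following property. For every positive squarefree $d\equiv 1\bmod 4$ divisible by $d_0$, the field $\qq(\sqrt{-d})$ has an everywhere unramified Galois extension with group $G_n$. In particular, a positive proportion of imaginary quadratic fields have such an extension.

The same holds for every finite direct product of groups obtained in this way, where $q$ and the series may vary, and for every quotient of such a product.
\end{theorem}

The theorem comes from the following result over $\qq$.

\begin{theorem}\label{thm:Q}
Let $(G_n)$ be as above. For infinitely many $n$ there is a $\qq$-regular Galois extension of $\qq(t)$ with group $G_n$, all of whose inertia groups have order at most $2$. It has infinitely many linearly disjoint specializations $L/\qq$ with group $G_n$ such that every prime has ramification index at most $2$ in $L$, and $L(\sqrt{-1})/\qq(\sqrt{-1})$ is unramified above $2$.
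\end{theorem}

Many classical groups are known to be Galois groups over $\qq$, notably through Katz's middle convolution \cite{Ka2,DR}; see also \cite{Ne}. Those results give no such bound on ramification. Our values of $n$ are large and not explicit, so the groups $SL_2(p)$ themselves are not covered. The proof uses the classification of finite simple groups, through Theorem \ref{thm:GS}.

\section{Some further motivation}

Let $p$ be the characteristic of $\ff_q$. Classical groups over $\ff_q$ usually arise from the mod $p$ cohomology of a family of varieties. Away from $p$, inertia is governed by the way the family degenerates. At $p$, different Hodge weights give different powers of the cyclotomic character, so one expects inertia whose order grows with $p$. This is the ramification left over in \cite[Theorem 1.2]{Ko1}.

Over a $p$-adic field, the cyclotomic characters can be cancelled by tamely ramified twists, provided that the twist varies correctly with the Hodge weight. We arrange this with a hypergeometric sheaf whose exponents are a small perturbation of those of the Dwork family (cf.\ \cite{HST} for the use of that family to control local behavior). Patching then makes all local monodromies involutions. The result is only a $p$-adic point on a large Hurwitz space, on which we cannot find rational points.

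We therefore take an algebraic point whose field of definition has ramification indices at most $2$, and form the additive convolution of all conjugates of the corresponding sheaf. The convolution is defined over $\qq$, and its monodromy group is classical of the same type. Definition \ref{def:good} singles out a local condition which survives any odd number of convolution factors. We use this descent twice: first for orthogonal groups over $\ff_p$, and then to reach all four types over $\ff_q$. In the last step we specialize near one well-behaved fiber, as in \cite{KNS,Ko1}.

\section{Prerequisites}

Throughout, $p$ is an odd prime and $q$ is a power of $p$. Base fields $k$ have characteristic $0$, their absolute Galois group is $G_k$, and $\omega$ is the mod $p$ cyclotomic character.

\subsection{Classical groups}
A space $V$ of \emph{linear}, \emph{unitary}, \emph{symplectic} or \emph{orthogonal type} is, respectively, an $\ff_q$-space, a nondegenerate hermitian $\ff_{q^2}$-space, or an $\ff_q$-space with a nondegenerate alternating or symmetric form. We write $G(V)$ for $SL(V)$, $SU(V)$, $Sp(V)$ or $\Omega(V)$. We call $V$ \emph{split} if $4\mid\dim V$ and the form, if there is one, is hyperbolic. In that case $-1\in G(V)$. If also $\dim V\ge16$, then $G(V)$ is quasisimple, absolutely irreducible, and generated by \emph{quadratic} elements, i.e., elements $g\ne1$ with $(g-1)^2=0$.

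An orthogonal involution lies in $\Omega(V)$ if and only if its $(-1)$-eigenspace has even dimension and square Gram determinant. Two such involutions are conjugate in $\Omega(V)$ if these dimensions agree.

\begin{theorem}[{Guralnick--Saxl \cite[Theorem 7.1]{GS}}]\label{thm:GS}
Let $n>10$, and let $\Gamma\le GL_n(\overline{\ff}_p)$ be finite, irreducible, primitive and tensor-indecomposable. Suppose that a nonscalar element has an eigenspace of codimension less than $\sqrt n/2$. Then $\Gamma$ is a classical group in a natural representation, or, up to scalars, an alternating or symmetric group on its deleted permutation module.
\end{theorem}

The next statement is a special case of the Conway--Parker theorem, in the form due to Ellenberg, Venkatesh and Westerland.

\begin{theorem}[{\cite[Theorems 2.5 and 3.1]{Wo2}}]\label{thm:CP}
Let $G$ be a finite perfect group generated by a conjugacy class $C$. Suppose that the kernel of the universal central extension of $G$ is generated by commutators of lifts of commuting pairs $(x,y)\in C\times G$. Then for all large $\mu$, the braid group is transitive on the generating tuples in $C^\mu$ with any given product.
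\end{theorem}

\subsection{Sheaves on the affine line}
A \emph{sheaf over $k$} will mean the direct image to $\Aff^1_k$ of a lisse sheaf on a dense open subset, with coefficients in a finite field of characteristic $p$. Equivalently, it is a representation of $G_{k(x)}$. We write $\Mon(\cF)$ for the geometric monodromy group. It is generated by the \emph{tuple} of $\cF$, that is, the local monodromies at the finite singular points along a standard system of loops. The \emph{drop} at such a point is the codimension of the inertia invariants. Put
$$H(\cF)=H^1_c(\Aff^1_{\overline k},\cF).$$
If $\cF$ has no inertia invariants at $\infty$, this is its only cohomology group, with or without supports. Its dimension is then the total drop minus the rank.

Representations of $G_{k((z))}$ and of $G_{k((1/z))}$ are both identified with lisse sheaves on $\Gm$. For a rational function $g$, the rank one sheaf belonging to $\sqrt g$ is written $g^{1/2}$.

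\begin{definition}
A \emph{block} is a sheaf $\cF$ whose local monodromy is $-1$ at $\infty$ and has order $2$ at each finite singular point $u$. We write $\Phi_u(\cF)$ for the $(-1)$-eigenspace at $u$, and $\Psi(\cF)$ for the stalk at $\infty$ of $\cF\otimes x^{1/2}$.
\end{definition}

Both $\Psi(\cF)$ and $H(\cF)$ are $G_k$-modules. Replacing $\cF(x)$ by $\cF(cx)$ leaves $H$ unchanged and twists $\Psi$ by $c^{1/2}$.

For an odd prime $\ell$, let $K_\ell$ be the unique quadratic extension of $\qq_\ell^{ur}$, and put $K_2=\qq_2^{ur}(\sqrt{-1})$. Define $\theta\colon G_{K_\ell}\to\ff_p^\times$ to be trivial if $\ell\ne p$. If $\ell=p$, let it be the Kummer character of $\varpi^{1/(p-1)}$, where $\varpi$ is a uniformizer of $K_p$. This is independent of $\varpi$, and hence invariant under $\Gal(K_p/\qq_p)$. For all $\ell$ we have
$$\theta^2=\omega\quad\text{on }G_{K_\ell},\qquad \sqrt{-1}\in K_\ell .$$

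\begin{definition}\label{def:good}
A block over $K_\ell$ is \emph{good} if $G_{K_\ell}$ acts trivially on $\Psi$ and through the scalar $\theta^{-1}$ on $H$. A block over $\qq$ is \emph{good} if it is good over every $K_\ell$.
\end{definition}

A \emph{family} of sheaves over a connected variety $X$ is a lisse sheaf on the complement in $\Aff^1_X$ of a divisor which is finite \'etale over $X$. In a family of blocks, the monodromy group and the drops are constant, and $\Psi$ and $H$ are lisse sheaves on $X$. By Krasner's lemma, the good points form an open subset of $X(K_\ell)$.

\subsection{Patching}
The following lemma is formal patching (cf.\ \cite{HS,ACV}), together with its effect on $H$.

\begin{lemma}\label{lem:patch}
Let $\cF$ be a sheaf over $k$ without inertia invariants at $\infty$. At each of finitely many closed points $u$, suppose that the local representation in the coordinate $x-u$ is $M_u^0\oplus M_u$, where $M^0_u$ is unramified and $M_u$ has no inertia invariants. Let $\cG_u$ be a sheaf over $k(u)$ whose local representation at $\infty$ is $M_u$. Then there are a smooth connected curve $Y/k$, a point $P\in Y(k)$ with local parameter $t$, and a family $\cF'$ over $Y\setminus\{P\}$ such that the following hold.
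\begin{itemize}
\item[a)] The tuple of $\cF'$ is obtained from that of $\cF$ by replacing the entry at each geometric point above $u$ by the tuple of $M_u^0\oplus\cG_u$. For some $N\ge1$, the new singular points are the $u+t^Nv$, with $v$ singular for $\cG_u$.
\item[b)] The local representation at $\infty$ and the sheaf $H(\cF')$ extend over $P$. Their values at $P$ are the local representation of $\cF$ at $\infty$ and
$H(\cF)\oplus\bigoplus_u\mathrm{Ind}_{k(u)}^kH(\cG_u)$.
\end{itemize}
If all data carry compatible forms, then $\cF'$ carries a form of the same type.
\end{lemma}

\begin{proof}
Let $N$ be divisible by the orders of all local monodromies involved. Blow up $\PP^1_{k[[t]]}$ so that a new component with coordinate $z=(x-u)/t^N$ appears at each $u$. Give each node the orbifold chart $[\{\xi\eta=t\}/\mu_N]$, where $\xi^N=x-u$ and $\eta^N=1/z$. Also take $N$-th root stacks along $\infty$ and along the sections which are to be the singular points.

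By hypothesis, $\cF$ and the $M_u^0\oplus\cG_u$ glue to a lisse sheaf on the special fiber. By Grothendieck's existence theorem it extends uniquely over $k[[t]]$, and so do forms. The generic fiber $\cF'$ satisfies a).

We compute its nearby cycles on $\PP^1_{k[[t]]}$. Away from the points $u$ they equal $\cF$. Over the henselization at $u$, the sheaf $\cF'$ is the sum of $M^0_u$ and a second summand. On the blown-up model, the nearby cycles of that summand vanish at the node, since a local system on an annulus without invariants has no cohomology. On the rest of the new component they equal $\cG_u$. So the nearby cycles are $\cF\oplus\bigoplus_uH(\cG_u)[-1]$, with the last terms supported at the points $u$, and inertia at $t=0$ acts trivially. This gives the assertion on $H$. The assertion at $\infty$ holds because the sheaf is lisse along the root stack there.

The singular divisor is defined over $k(t)$. Hence $\cF'$ descends to the algebraic closure of $k(t)$ in $k((t))$, which has the same absolute Galois group as $k((t))$. Spreading out gives $Y$ and $P$.
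\end{proof}

If $k=K_\ell$, the fiber at any $k$-point near $P$ has the invariants listed in b). We say that it is obtained by \emph{inserting} $\cG_u$ at $u$.

\subsection{Convolution of conjugate blocks}
Additive convolution modulo constant sheaves goes back to Katz \cite{Ka1,Ka2}; see \cite{KS} for arbitrary coefficient fields. Let $\kappa$ be the character of $k(\sqrt{-1})/k$.

\begin{proposition}\label{prop:conv}
Let $F$ be an \'etale $k$-algebra of odd degree $s=2e+1$. Let $\cF_1,\dots,\cF_s$ be the conjugates of a block over $F$, that is, of one block over each factor of $F$, all with the same coefficient field. There is a block $\cV=\cF_1*\dots*\cF_s$ over $k$, whose formation commutes with extension of $k$, with the following properties.
\begin{itemize}
\item[a)] Geometrically, $\Phi_w(\cV)=\bigoplus_{u_1+\dots+u_s=w}\bigotimes_i\Phi_{u_i}(\cF_i)$.
\item[b)] Suppose $F=k^s$. For $I\subseteq\{1,\dots,s\}$ and $j=\lfloor |I|/2\rfloor$, put
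$$V_I=\bigotimes_{i\in I}\Psi(\cF_i)\otimes\bigotimes_{i\notin I}H(\cF_i)\otimes\kappa^j\omega^{e-j}.$$
Then $\Psi(\cV)=\bigoplus_{|I|\text{ odd}}V_I$ and $H(\cV)=\bigoplus_{|I|\text{ even}}V_I$.
\item[c)] If the block over $F$ has one of the four types, then $\cV$ has the same type. When there is a form, the decomposition of $\Psi(\cV)$ is orthogonal, and each $V_I$ carries a multiple of the tensor product form. Here $H(\cF_i)$ carries the cup product.
\item[d)] If $k=K_\ell$, $F=k^s$ and all $\cF_i$ are good, then $\cV$ is good.
\end{itemize}
\end{proposition}

\begin{proof}
Call a complex on $\Aff^1$ negligible if its cohomology sheaves are geometrically constant, and write $\equiv$ for isomorphism modulo negligible complexes. Put $P*_!Q=R\,\mathrm{add}_!(P\boxtimes Q)$. This is negligible if one factor is.

The complex $P(x)\otimes Q(y-x)$ is lisse on a punctured neighborhood of $x=\infty$ in $\PP^1_x\times\Aff^1_y$. So $x=\infty$ contributes no vanishing cycles, and the map $R\,\mathrm{add}_!\to R\,\mathrm{add}_*$ has negligible cone. The Thom--Sebastiani theorem \cite{Ma} thus gives a natural isomorphism of vanishing cycles
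$$\phi_w(P*_!Q)=\bigoplus_{u+v=w}\phi_uP\otimes\phi_vQ,$$
compatible with monodromy.

The sheaf $\boxtimes_i\cF_i$ descends to the Weil restriction of $\Aff^1_F$. Push it forward with compact supports along the trace map to $\Aff^1_k$, shift by $s$, and twist by $\omega^e$. The vanishing cycles of the result lie in perverse degree $0$, are given by a), and have monodromy $(-1)^s=-1$. So all its perverse cohomology sheaves except the zeroth are negligible. In the zeroth, take the smallest subobject with negligible quotient, and divide it by its largest negligible subobject. Since the vanishing cycles have monodromy $-1$, the outcome is $\cV[1]$ for a sheaf $\cV$ whose finite local monodromies are involutions.

Let $\spe(P)$ be the nearby cycles of $P(x/\lambda)$ at $\lambda=0$ (cf.\ \cite{Ve}), with $G_k$ acting by means of a compatible system of roots of $\lambda$. On $\Gm$ it is the local representation of $P$ at $\infty$. Nearby cycles preserve perversity and commute with duality and external products \cite[\S4]{Il}. Near $x=\infty$, all complexes involved are lisse outside the normal crossings divisor $\lambda/x=0$. Therefore $\spe$ commutes with $R\Gamma$, $R\Gamma_c$ and $*_!$.

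The extensions of $x^{1/2}$ to $0$ by zero and by derived direct image agree, and they have no cohomology on $\Aff^1$. It follows that for any block,
$$\spe(\cF[1])=\bigl(\Psi(\cF)\otimes x^{1/2}[1]\bigr)\oplus\bigl(H(\cF)\otimes\delta_0\bigr),$$
where $\delta_0$ is the skyscraper sheaf at $0$. Moreover,
$$x^{1/2}[1]*_!x^{1/2}[1]\equiv\kappa\omega^{-1}\otimes\delta_0 .$$
Indeed, the left side has a constant sheaf in degree $-1$, and its degree $0$ sheaf is supported at $0$ with stalk $H^2_c(\Gm,\kappa)$. Expanding, we find
$$\spe(\cV[1])\equiv\bigoplus_{|I|\text{ odd}}V_I\otimes x^{1/2}[1]\ \oplus\bigoplus_{|I|\text{ even}}V_I\otimes\delta_0 .$$
Neither side has a nonzero negligible subobject or quotient, since these are detected by $H^{-1}$ and $H^1_c$. So the two sides are isomorphic. Thus $\cV$ is a block, and b) holds.

For c), take the cup product in degree $2e$ on the fibers of the trace map. The degree is even and $s$ is odd, so this form has the same type as the given ones. It has values in the constant sheaf because of the twist by $\omega^e$. It induces a nondegenerate form on $\cV$, because forgetting supports is an isomorphism modulo negligible complexes. The two summands of $\spe(\cF_i[1])$ are orthogonal, which gives the rest of c). Finally, d) follows from b), since $\kappa=1$ and $\omega=\theta^2$ over $K_\ell$.
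\end{proof}

The $\cF_i$ are \emph{in general position} if the sums $u_1+\dots+u_s$ of singular points are pairwise distinct. The squares are Zariski dense in $F$, so this can always be achieved by a substitution $x\mapsto c^2x$ with $c\in F^\times$. Such a substitution changes neither $\Psi$ nor $H$.

\subsection{Algebraic points with small ramification}
We need a variant of Moret-Bailly's theorem \cite{MB} with a condition at every prime. The second step of the proof follows his method. For lisse sheaves $\Psi$ and $H$ on a variety, we define good $K_\ell$-points as in Definition \ref{def:good}.

\begin{proposition}\label{prop:points}
Let $X/\qq$ be a smooth, geometrically irreducible, quasi-projective variety of positive dimension. Let $X^\circ$ be a dense open subset, and let $\Psi,H$ be lisse sheaves on $X$. Suppose that $X$ has a good $K_\ell$-point for every $\ell$. Then there are a nonzero \'etale $\qq$-algebra $F$ and $x\in X^\circ(F)$ such that, for every $\ell$, every homomorphism $F\to\overline{\qq}_\ell$ has image in $K_\ell$ and takes $x$ to a good point.

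If $X$ is a curve with a rational point $P$ which is good for every $\ell$, then $F$ can be taken of odd degree.
\end{proposition}

\begin{proof}
\emph{Step 1.} By openness, for each $\ell$ there is a good point in $X^\circ$ which is algebraic over $\qq$. Any closed point of $X$ gives good points for almost all $\ell$. So finitely many closed points $x_i$ suffice for all $\ell$; in the second case we use just $P$. By Bertini's theorem, a smooth geometrically irreducible curve in $X$ passes through them.

On its completion choose a function $h$ with $h(x_i)=1$ and with a simple zero at each boundary point, and at least one simple zero in all. Adjoin $h^{1/N}$ for sufficiently divisible $N$. We obtain a smooth projective geometrically irreducible curve $Y$, of genus $g$ say. The $x_i$ lift to $Y$, and by Abhyankar's lemma $\Psi$ and $H$ extend to lisse sheaves on $Y$.

Choose a finite set $S$, containing $p$ and all primes $\le2g+4$, such that $Y$ has a smooth projective model over $\zz[1/S]$ on which $\Psi$ and $H$ are lisse. For $\ell\notin S$, every point of $Y(K_\ell)$ is good.

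\emph{Step 2.} For $\ell\in S$, call a reduced effective divisor on $Y_{\qq_\ell}$ admissible if all its geometric points are good $K_\ell$-points lying over $X^\circ$. This is an open condition, and nonzero admissible divisors $D_\ell$ exist. By adding nearby copies, we may assume that all $D_\ell$ have the same even degree $>2g$, equal to the degree of a line bundle $\cM_0$ on $Y$.

The group $\mathrm{Pic}^0_Y(\qq_\ell)$ is profinite. So for sufficiently divisible $n$, the class of $\cM_0^n(-nD_\ell)$ is as close to $0$ as we wish. Subtract from $\cM_0^n$ a sum of $n-1$ disjoint small perturbations of $D_\ell$. The remaining class is close to that of $D_\ell$. It contains admissible divisors, since the Abel--Jacobi map is smooth in this degree. It is base point free, so one of these divisors avoids the previous ones.

Thus $\cM=\cM_0^n$ has a section with admissible divisor over each $\qq_\ell$, $\ell\in S$. In the second case we take $\cM=\cM_0^n(P)$, of odd degree, and subtract in addition one $\qq_\ell$-point near $P$. We may assume $\deg\cM\ge5g+3$.

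\emph{Step 3.} Extend $\cM$ to the model. In the affine space of its sections, let $Z$ be the closed subset of sections vanishing to order at least $3$ at some point. By Riemann--Roch, $Z$ has codimension at least $2$.

We claim that the complement of $Z$ has an $\ff_\ell$-point for each $\ell\notin S$. Consider the proportion of sections which are nonzero and have a triple zero at a given closed point of degree $a$. It is at most $\ell^{-3a}$ if $a\le g$, and at most $\ell^{g-3a}$ in general, hence always at most $\ell^{-2a}$. There are at most $(2g+2)\ell^a$ such points. So the proportion of sections in $Z$ is at most $\ell^{-1}+(2g+2)/(\ell-1)<1$.

The complement of a closed subset of codimension at least $2$ in affine space satisfies strong approximation away from $\infty$ \cite[Lemma 1.1]{We}. Hence there is a section over $\zz[1/S]$ whose divisor is admissible at all $\ell\in S$, and which avoids $Z$ modulo all $\ell\notin S$. Write its divisor on $Y$ as $\mathrm{Spec}\,F$. For $\ell\notin S$ the reduction has multiplicities at most $2$. So every point of the divisor has degree at most $2$ over $\qq_\ell^{ur}$, and is therefore defined over $K_\ell$.
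\end{proof}

\section{Proof of Theorem \ref{thm:Q}}

\subsection{Good blocks over local fields}
Suppose first that $p\ge5$. Put $K=K_p$ and $m=(p-1)/2$, and let $r=2f+1$ be the odd one of the numbers $m$ and $m-1$. The field $K$ contains all roots of unity of order prime to $p$. So for $a\in\zz_{(p)}/\zz$ and a rational function $g$ there is a Kummer sheaf $g^a$, with coefficients in $\overline{\qq}_p$ or, by reduction, in $\overline{\ff}_p$. In this notation $\theta=\varpi^{1/2m}$. Put
$$\beta=\frac{m}{p^f+1}+\frac{m-1}{2}.$$
This has order $p^f+1$ in $\qq/\zz$. Indeed, if $m$ is odd, it is prime to $p^f+1$. If $m$ is even, the first summand has odd order $(p^f+1)/2$.

\begin{lemma}\label{lem:hyp}
There is a good, geometrically absolutely irreducible, orthogonal block $\cS$ of rank $r$ over $K$, with coefficients in $\ff_p$. It has $m$ nonzero singular points, each of drop $1$. Its local exponents at $0$ are $(m-1)/2$ and $p^j\beta$ for $0\le j<2f$.
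\end{lemma}

\begin{proof}
Consider the sets
\begin{align*}
A&=\{\tfrac{a}{2m}: 0<a<2m,\ a\equiv m \bmod 2\},\qquad
A'=\{\tfrac{a}{2m}: 0<a<2m,\ a\not\equiv m\bmod 2\},\\
B&=\{0\}\cup\{\pm \tfrac{p^j}{p^f+1}:0\le j<f\}.
\end{align*}
Write $A=\{a_1,\dots,a_r\}$ and $B=\{b_1,\dots,b_r\}$. Modulo $\zz$, both sets are stable under multiplication by $-1$ and by $p$. Also $|b_i|<1/2m$, so they are disjoint modulo $\zz$.

Let $\cH[1]$ be the multiplicative convolution of the $x^{b_i}(1-x)^{a_i-b_i}[1]$ on $\Gm$. Then $\cH$ is the hypergeometric sheaf of rank $r$ (see \cite[Chapters 5 and 8]{Ka1} and \cite{BH}). Geometrically it is $\bigoplus x^{b_i}$ at $0$ and $\bigoplus x^{a_i}$ at $\infty$. Its only other singularity is a pseudoreflection at $1$, of determinant $-1$ because $\sum(a_i-b_i)=r/2$. We reduce it modulo $p$. All exponents have order prime to $p$, so these local descriptions persist. By Levelt's argument \cite[\S3]{BH}, valid over any field, the reduction is absolutely irreducible and is geometrically determined by its exponents.

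For $\chi=a/2m\in A\cup A'$, the K\"unneth formula gives
$$M_\chi(\cH):=H^1_c(\mathbb{G}_{m,\overline K},\cH\otimes x^{-\chi})=\bigotimes_{i=1}^rH^1_c\bigl(\mathbb{G}_{m,\overline K},\,x^{b_i-\chi}(1-x)^{a_i-b_i}\bigr).$$
Each factor is a line. If $\chi=a_i$, the $i$-th factor is the stalk at $\infty$, on which $G_K$ acts trivially.

Otherwise the factor is an eigenspace in $H^1$ of a Fermat curve of degree prime to $p$. Its Hodge type is determined by the following sum of fractional parts, and the two values give opposite types:
$$\langle b_i-\chi\rangle+\langle a_i-b_i\rangle+\langle\chi-a_i\rangle=\begin{cases}1&\text{if }\chi>a_i,\\2&\text{if }\chi<a_i.\end{cases}$$
Multiplying all exponents by $p$ fixes $\chi$ and $a_i$ and replaces $b_i$ by another element of $B$. So the Hodge type is constant on the Frobenius orbit of the eigenspace. The Fermat curve has good reduction, and the factor of its $p$-divisible group belonging to this orbit is therefore \'etale or multiplicative. Accordingly, $G_K$ acts on the line by $1$ or by $\omega^{-1}=\theta^{-2}$.

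Thus there is a sign $\varepsilon$, independent of $i$ and $\chi$, such that the character on this line is $\theta^{-1+\varepsilon\sgn(\chi-a_i)}$. Since $\sum_i\sgn(\chi-a_i)=a-m$, we obtain
$$M_\chi(\cH)=\theta^{1-r+\varepsilon(a-m)}\quad(\chi\in A),\qquad M_\chi(\cH)=\theta^{-r+\varepsilon(a-m)}\quad(\chi\in A').$$
The substitution $x\mapsto cx$ multiplies $M_\chi$ by $c^\chi$. Hence $\cH_1=\cH(\varpi^{-\varepsilon}x)\otimes\theta^{r-1+\varepsilon m}$ satisfies
\begin{equation}\label{eq:mellin}
M_\chi(\cH_1)=1\quad(\chi\in A),\qquad M_\chi(\cH_1)=\theta^{-1}\quad(\chi\in A').
\end{equation}

For $\chi\in A$, the boundary map identifies the inertia invariants of $\cH_1\otimes x^{-\chi}$ at $\infty$ with $M_\chi(\cH_1)$. So the local representation of $\cH_1$ at $\infty$ is $\bigoplus x^{a_i}$ already over $K$. By rigidity, the dual and the Frobenius twist of $\cH_1$ differ from $\cH_1$ by characters of $G_K$. Comparison at $\infty$ shows that these characters are trivial. Hence $\cH_1$ can be realized over $\ff_p$ and is self-dual. Its rank is odd, so it is orthogonal.

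Now put
$$\cS=\cH_1(x^m)\otimes x^{(m-1)/2}.$$
Its finite singularities are as stated. At $\infty$ it is a sum of copies of $x^{1/2}$, so $\Psi(\cS)$ is trivial. By the projection formula, $H^1_c(\mathbb{G}_{m,\overline K},\cS)$ is the sum of the $M_\chi(\cH_1)$ for $\chi\in A'$, together with $M_0(\cH_1)$ if $m$ is odd. That last line is the image of the stalk $\cS_0$, which is the kernel of the map onto $H(\cS)$. By \eqref{eq:mellin}, $G_K$ acts on $H(\cS)$ through $\theta^{-1}$.

Finally, suppose that $\cS$ were geometrically reducible. By Clifford theory, $\cH$ would be invariant under twisting by some nontrivial $x^{j/m}$. This is impossible, since $0\in B$ and $j/m\notin B+\zz$.
\end{proof}

For $p\ge7$, the word ``block'' in Lemma \ref{lem:hyp} is to be read with an exception at $0$, where the local monodromy has order $p^f+1$. The next proposition removes this exception. It also supplies many singular points.

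Call an orthogonal block over $k$ with coefficients in $\ff_p$ \emph{$R$-rich} if some conjugacy class of its monodromy group generates an absolutely irreducible group and contains the local monodromies at $R$ singular points, no two of them conjugate over $k$. For $p=3$ put $r=1$.

\begin{proposition}\label{prop:local}
Given $R$, there are arbitrarily large odd $d$ with the following properties.
\begin{itemize}
\item[a)] Over $K_p$ there is a good $R$-rich block of rank $r$ and total drop $rd$, all of whose drops divide $\max(1,r-1)$.
\item[b)] Over each $K_\ell$ with $\ell\ne p$ there is a good $R$-rich block of rank $1$ and total drop $d$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Rank one.} Let $\ell\ne p$ or $\ell=p=3$. Let $y^2=g(x)$, with $g$ a monic cubic, be the Tate curve with parameter $\ell^{2p}$. Its $2p$-torsion is rational over $K_\ell$. For $\ell\ne p$, the block $g^{1/2}$ is therefore good. For $\ell=p=3$ we have $\theta=\varpi^{1/2}$, and $(\varpi g(\varpi x))^{1/2}$ is good. For $\ell=p=5$, the block $\cS$ is good and has rank one.

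In each case we have a good block $\cG$ with three singular points, at least one of them rational. At a rational singular point the local representation is $(cz)^{1/2}$ for some $c$, so we may insert $\cG(cz)$ there. The result is good. It has two more singular points and at least one more Galois orbit of them, and one of them is again rational. Repeating this proves b), and also a) for $p\le5$, for all large odd $d$.

\emph{The case $\ell=p\ge7$.} The local representation of $\cS$ at $0$ is an orthogonal sum $L\oplus M$. Here $L$ is a line, and the local monodromy $T$ acts irreducibly on $M$, with order $p^f+1$. Identify $M$ with $\ff_{p^{2f}}$, and write $\bar y=y^{p^f}$. The form on $M$ is $\mathrm{Tr}(\lambda y\bar y')$ with $\lambda=\bar\lambda$, and the centralizer of $T$ in $O(M)$ is $\mu_{p^f+1}$. By Kummer theory, every character $G_K\to\mu_{p^f+1}$ equals $c^\beta$ for some $c\in K^\times$. In particular $M=(cz)^\beta$ for some $c$.

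We construct, for each $j\ge0$, an orthogonal sheaf $\cG_j$ on the space $M$ such that:
\begin{itemize}
\item its local representation at $\infty$ is $z^\beta$;
\item $G_K$ acts on $H(\cG_j)$ through $\theta^{-1}$;
\item its singularities are two involutions of drop $f$, and $2j$ rational points with local monodromy $-1$.
\end{itemize}

For $j=0$, put $z=w+1/w$. The sheaf $w^\beta$, regarded over $\ff_p$, descends to the $z$-line if $w\mapsto1/w$ acts by $y\mapsto\bar y$. The descended sheaf $\cG_0$ has involutions of drop $f$ at $z=\pm2$. Its total drop equals its rank, so $H(\cG_0)=0$.

For the induction step, let $\cN_\gamma=z^\gamma(1-1/z)^{1/2}$ for $\gamma\in\{\beta,\beta+\frac12\}$. Its local representations are $z^\gamma$ at $\infty$ and $z^{\gamma+1/2}$ at $0$. The space $H(\cN_\gamma)$ is a line over $\ff_{p^{2f}}$; write $H(\cN_\beta)=\theta^{-1}\nu$. The dual of $\cN_\beta$ is isomorphic both to its conjugate $\overline{\cN}_\beta$ and to $\cN_{\beta+1/2}(1/z)$. Poincar\'e duality thus gives
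$$\nu\bar\nu=1,\qquad H(\cN_{\beta+1/2})=\theta^{-1}\nu^{-1}.$$
So $\nu=c_0^\beta$ for some $c_0\in K^\times$, and $\nu^2=(c_0^2)^{\beta+1/2}$.

Both $\nu^{-1}\otimes\cN_\beta$ and $\nu\otimes\cN_{\beta+1/2}(c_0^{-2}z)$ have $H=\theta^{-1}$. The local representation of the first at $0$ equals that of the second at $\infty$. Insert the second into the first at $0$. The local representations of the result at $0$ and at $\infty$ are both of the form $(c'z)^\beta$. So we can insert a rescaled copy of $\cG_j$ at $0$ and then rescale the whole. This gives $\cG_{j+1}$.

Now insert $\cG_j(cz)$ into $\cS$ at $0$. If $m$ is even, then $L$ is ramified, and we insert $\cG_j(cz)\oplus L(z-v)$ instead, for a general $v\in K$. By Lemma \ref{lem:patch}, we obtain a good orthogonal block $\cF$. Its drops lie in $\{1,f,2f\}$, and its total drop is $2m-1+4fj$. This number is odd. It is divisible by $r$ for infinitely many $j$, since $\gcd(4f,r)=1$.

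It remains to check richness. At $2j$ rational points, the local monodromy is the negative of the reflection in $L$. The group $\Mon(\cF)$ contains $\Mon(\cS)$, so it is absolutely irreducible. Join two conjugates of $L$ if they are not orthogonal. The connected components of this graph span subspaces which form an orthogonal decomposition, and $\Mon(\cF)$ permutes these transitively.

The subspace containing $L$ is $T$-stable, so it is $L$ or the whole space. In the first case, $T$ would permute $2f$ orthogonal lines of $M$ transitively, and would have order at most $4f<p^f+1$ on $M$. So the graph is connected. The reflections in the conjugates of $L$ therefore generate an absolutely irreducible group, and so do their negatives.
\end{proof}

\subsection{Enlarging the monodromy group}

\begin{lemma}\label{lem:refine}
Let $W$ be a split space of any of the four types, with $\dim W\ge16$. Let $\cA$ be a $|G(W)|$-rich block over $k$, with underlying space $V_0$. For each drop $\delta$ of $\cA$, let $e(\delta)$ be a proper divisor of $\dim W$ which is divisible by $4$. Then there are $Y$ and $P$ as in Lemma \ref{lem:patch}, and a family of blocks over $Y\setminus\{P\}$ of the same type as $W$, such that:
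\begin{itemize}
\item[a)] each singular point of $\cA$ of drop $\delta$ is replaced by $\dim W/e(\delta)$ points of drop $\delta e(\delta)$;
\item[b)] $\Psi$ and $H$ extend over $P$, with stalks $\Psi(\cA)\otimes W$ and $H(\cA)\otimes W$;
\item[c)] the monodromy group is $G(V_0\otimes W)$.
\end{itemize}
\end{lemma}

\begin{proof}
For each closed singular point $u$, of drop $\delta$, choose a decomposition $W=\bigoplus_iW_{u,i}$ into split subspaces of dimension $e(\delta)$, orthogonal if there is a form. The ramified part of the local representation of $\cA$ at $u$ is $\Phi_u\otimes z^{1/2}$, with $\Phi_u$ a $G_{k(u)}$-module. Apply Lemma \ref{lem:patch} to $\cA\otimes W$ and the sheaves
$$\cG_u=\bigoplus_i\Phi_u\otimes W_{u,i}\otimes(z-i)^{1/2}.$$
Since $H(\cG_u)=0$, we get a) and b). The spaces $\Phi_u\otimes W_{u,i}$ are split, so the monodromy group $\Gamma$ lies in $G(V_0\otimes W)$. It contains $\Mon(\cA)\otimes1$.

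At the $|G(W)|$ points provided by richness, choose the decompositions so that the involutions with $(-1)$-eigenspace $W_{u,1}$ run through a whole conjugacy class of $G(W)$. They then generate $G(W)$. Write the elements of the distinguished class of $\Mon(\cA)$ as $1-2E$, with $E$ an orthogonal projector. Conjugating by $\Mon(\cA)\otimes1$, we see that $\Gamma$ contains $E\otimes g+(1-E)\otimes1$ for all these $E$ and all $g\in G(W)$.

Choose a basis $(w_i)$ of $W$. If there is a form, take it hyperbolic and indexed by $\pm1,\pm2,\dots$. Let $\ff$ be the coefficient field of $W$. For $|i|\ne|j|$ and $a\in\End(V_0)\otimes\ff$, let $x_{ij}(a)$ be the elementary transformation $v\otimes w_j\mapsto v\otimes w_j+av\otimes w_i$, completed to an isometry in the usual way if there is a form. We have shown that $x_{ij}(\lambda E)\in\Gamma$ for all $\lambda\in\ff$. Moreover,
$$x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jl}(b)]=x_{il}(ab)\quad(|i|,|j|,|l|\text{ distinct}).$$
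By absolute irreducibility, the elements $1-2E$ generate the algebra $\End(V_0)$. The ring generated by the $E$ is a nonzero ideal in it, hence all of it. So $\Gamma$ contains every $x_{ij}(a)$. These elements and their commutators include the root subgroups of $G(V_0\otimes W)$, which proves c).
\end{proof}

\subsection{The monodromy group of a convolution}
Call a block of one of the four types \emph{large} if its underlying space $V$ is split, its monodromy group is $G(V)$, and every drop $\delta$ satisfies $4\mid\delta$ and $4\delta^2<\dim V$. For a large block, $\dim\Psi$ and $\dim H$ are both divisible by $4$.

\begin{proposition}\label{prop:large}
In Proposition \ref{prop:conv}, suppose that the $\cF_i$ are large, of the same type, and in general position. In the orthogonal case with $s\ge3$, we also allow $\cF_s=x^{1/2}$. Then $\cV$ is large.
\end{proposition}

\begin{proof}
We may assume $s\ge3$ and work over $\cc$. Let $V$ be the underlying space of $\cV$, and put $n=\dim V$ and $\Gamma=\Mon(\cV)$. By Proposition \ref{prop:conv}, $n$ is divisible by $4$ and is at least the product of the ranks, while each drop is a product of drops. So the conditions on the drops hold.

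\emph{Local structure.} Replace $\cF_i(x)$ by $\cF_i(x/c_i)$. The tuples $(c_i)\in(\cc^\times)^s$ which give general position form a connected set. Over it, the convolutions form a family, in which the isomorphisms of Proposition \ref{prop:conv}a) vary continuously. So for any one $i$, we may move all singular points of $\cF_i$ very close to $0$.

Let $Q$ be the $*_!$-product of the other $\cF_j[1]$. The monodromy on its vanishing cycles is $(-1)^{s-1}=1$. On a small disc about a singular point $w$ we therefore have $Q\equiv\phi_w(Q)\otimes\delta_w$. In the convolution with $\cF_i$, the part of $Q$ outside this disc contributes a negligible complex near $w$. Hence, on a smaller disc containing all the points $w+u_i$,
\begin{equation}\label{eq:local}
\cV\equiv\phi_w(Q)\otimes\cF_i(x-w).
\end{equation}
By naturality, \eqref{eq:local} induces the Thom--Sebastiani isomorphism on vanishing cycles.

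\emph{$\Gamma$ is absolutely irreducible.} A local subsystem of $\cV\otimes\overline{\ff}_p$ determines a subspace $U_u\subseteq\bigotimes_i\Phi_{u_i}$ for each tuple $u=(u_i)$ of singular points. Since $\cF_i$ is absolutely irreducible, the subsystem corresponds in \eqref{eq:local} to $U\otimes\cF_i$ for some $U\subseteq\phi_w(Q)$. Thus $U_u=U\otimes\Phi_{u_i}$, with $U$ independent of $u_i$. This holds for every $i$, so either all $U_u$ are zero or all are the full space. Then the subsystem or the quotient is constant. It is zero, because the monodromy at $\infty$ is $-1$.

\emph{$\Gamma$ is perfect and generated by quadratic elements.} Take $i=1$ and put $G_1=\Mon(\cF_1)$. The group $\Gamma$ is generated by the monodromy groups $\Gamma_w$ of the discs, and each $\Gamma_w$ is generated by involutions. By \eqref{eq:local}, $\Gamma_w$ preserves a filtration $V'\subseteq V''\subseteq V$. It acts trivially on $V'$ and $V/V''$, and it acts on $V''/V'$ as $G_1$ on a sum of natural modules. The kernel $N$ of $\Gamma_w\to G_1$ is a $p$-group.

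Choose an involution $\tau\in\Gamma_w$ above $-1\in G_1$, with eigenspaces $V^\pm$. By the Frattini argument, its centralizer $C$ maps onto $G_1$. We have $V^-\cong V''/V'$, and $C$ acts on $V^+$ through an abelian group. So the commutator subgroup $C'$ acts trivially on $V^+$ and maps isomorphically to $G_1$. In particular, $C'$ is perfect and is generated by elements which are quadratic on $V$. By Sylow's theorem, every involution of $\Gamma_w=N\rtimes C'$ is conjugate to one in $C'$. Hence $\Gamma_w$ is generated by conjugates of $C'$, which proves the claim. It follows that $\Gamma\le G(V)$.

\emph{Identification of $\Gamma$.} An element of order $p$ which permutes the summands of a direct sum nontrivially has a Jordan block of size $p\ge3$. So it is not quadratic, and $\Gamma$ is primitive. Suppose that $\Gamma$ preserved a decomposition $V_1\otimes V_2$ over $\overline{\ff}_p$ with $2\le\dim V_1\le\dim V_2$. Some local monodromy would be nonscalar on $V_1$, and its drop would be at least $\dim V_2\ge\sqrt n$. This is impossible, so Theorem \ref{thm:GS} applies.

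An alternating group of degree $>10$ has no quadratic element on its deleted permutation module. Since $\Gamma$ is perfect, it is therefore conjugate to $SL_n(q')$, $SU_n(q')$, $Sp_n(q')$ or $\Omega_n^\pm(q')$ for some power $q'$ of $p$. The type and $q'$ are determined by which Frobenius twists of $V$ are isomorphic to $V$ or to its dual, together with the sign of the invariant bilinear form, if any.

Each such isomorphism valid for $G(V)$ is valid for $\Gamma$. Conversely, one valid for $\Gamma$ is valid for the natural module of $G_1$, because that is the only nontrivial constituent of $V$ under $C'$. Hence $\Gamma=G(V)$. Finally, $V$ is split; in the orthogonal case this follows from $4\mid n$ and $-1\in\Omega(V)$.
\end{proof}

\subsection{Descent to $\qq$}

\begin{proposition}\label{prop:first}
There is a good large orthogonal block over $\qq$, with coefficients in $\ff_p$, all of whose drops are equal.
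\end{proposition}

\begin{proof}
Put $\delta_*=4\max(1,r-1)$, and let $N>4\delta_*^2$ be a multiple of $\delta_*$. Let $V$ and $W$ be split orthogonal $\ff_p$-spaces of dimensions $rN$ and $N$. Let $C$ be the class of involutions of drop $\delta_*$ in $\Omega(V)$.

Apply Proposition \ref{prop:local} with $R=|\Omega(V)|$ and $d$ large. Apply Lemma \ref{lem:refine} to the resulting blocks, with $e(\delta)=\delta_*/\delta$, using the space $W$ for $\ell=p$ and the space $V$ for $\ell\ne p$. Specialize near $P$. For every $\ell$ we obtain a good block over $K_\ell$ with monodromy group $\Omega(V)$, whose tuple consists of $\mu=drN/\delta_*$ elements of $C$.

Consider the space over $\qq$ of $\mu$-element subsets of $\Aff^1$. The tangential base point at $\infty$ with parameter $1/x$ splits the fundamental group of the universal punctured line. So the fundamental group of the base acts on the generating tuples in $C^\mu$ with product $-1$. Let $X$ be the corresponding finite \'etale cover. It carries a family of large blocks with trivial $\Psi$. Each of our local blocks has trivial $\Psi$, and so defines a good point of $X(K_\ell)$.

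We check that $X$ is geometrically irreducible. The universal central extension of $\Omega(V)$ is the double cover $\mathrm{Spin}(V)$. Let $x\in C$ have $(-1)$-eigenspace $U$. Let $y$ be the product of the reflections in two vectors of equal nonzero norm, one in $U$ and one in $U^\perp$. Then $y\in\Omega(V)$ commutes with $x$. In the Clifford algebra, $x$ lifts to a multiple of the product of an orthogonal basis of $U$. Conjugation by a lift of $y$ multiplies this by $\det(y|_U)=-1$. So Theorem \ref{thm:CP} applies for large $d$.

Proposition \ref{prop:points} now gives a block over an \'etale algebra $F$. Over each $K_\ell$, the algebra splits and all conjugates of the block are good. If the degree of $F$ is even, add a factor $\qq$ carrying the block $x^{1/2}$, which is good since its $H$ is zero. Rescale to general position and convolve. The result is good by Proposition \ref{prop:conv}d) and large by Proposition \ref{prop:large}. Its drops are equal by Proposition \ref{prop:conv}a).
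\end{proof}

\begin{proposition}\label{prop:second}
For each $q$ and each of the four types, there are good large blocks over $\qq$ of arbitrarily large rank.
\end{proposition}

\begin{proof}
Take the block of Proposition \ref{prop:first}, with singular set $\Sigma$. Let $\cA$ be the convolution of an odd number $s$ of copies, rescaled by rational squares to general position. It is good and large. Its drops are equal, so its finite local monodromies are conjugate. Its singular set is $\Sigma^s$ as a Galois set, and so has at least $|\Sigma|^s/|\Sigma|!$ orbits. Thus $\cA$ is as rich as we wish if $s$ is large.

Apply Lemma \ref{lem:refine} over $\qq$, with $W$ of the desired type and of dimension $16$, and with $e(\delta)=4$. Drops are multiplied by $4$ and the rank by $16$, so we get a family of large blocks over $Y\setminus\{P\}$. The rational point $P$ is good for every $\ell$. By Proposition \ref{prop:points}, there is a member of the family over an \'etale algebra of \emph{odd} degree, all of whose conjugates are defined and good over each $K_\ell$.

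After rescaling to general position, the convolution of these conjugates is a good large block over $\qq$ of the desired type. Convolving copies of it gives arbitrarily large rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
Take a block from Proposition \ref{prop:second}, with modules $\Psi_0$ and $H_0$. Let $\cV$ be the convolution of three copies in general position. It is good and large, and its geometric monodromy group $G$ belongs to the given series.

We claim that the arithmetic monodromy group is also $G$. It is generated by $G$ and the image of $G_\qq$ acting on $\Psi(\cV)$. By Proposition \ref{prop:conv}, $\Psi(\cV)$ is a sum of four modules $\Psi_0\otimes Z$, where
$$Z=H_0\otimes H_0\otimes\omega\qquad\text{or}\qquad Z=\Psi_0\otimes\Psi_0\otimes\kappa .$$
The characters $\det\Psi_0$ and $\det Z$ are trivial on every $G_{K_\ell}$. Their squares are thus unramified at all finite primes, and hence trivial. Both dimensions are even, so $\det(\Psi_0\otimes Z)=1$. This proves the claim except in the orthogonal case.

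In that case, $\Psi_0$ and $Z$ are orthogonal spaces of even dimension and square Gram determinant. So a reflection of either factor acts on $\Psi_0\otimes Z$ as an element of $\Omega(\Psi_0\otimes Z)$. Reflections generate the orthogonal groups of the factors, and the claim follows.

Substitute $x=t^{-2}$. Since $G$ is perfect, $\cV$ then defines a $\qq$-regular $G$-extension of $\qq(t)$, with inertia groups of order at most $2$. It is unramified at $t=0$, and its specialization there is the field cut out by $\Psi(\cV)$. That field embeds into every $K_\ell$.

By Beckmann's theorem \cite[Proposition 4.2]{Be}, there is a finite set $S$ of primes outside which every inertia group of every specialization is conjugate to a subgroup of a geometric inertia group. We may assume $2\in S$. Choose $t_0\in\qq$ close to $0$ at all $\ell\in S$, and let $L$ be the specialization at $t_0$. For $\ell\in S$, Krasner's lemma shows that $L$ embeds into $K_\ell$. For $\ell\notin S$, the ramification index is at most $2$. Hilbert's irreducibility theorem is compatible with these finitely many local conditions. By regularity, it gives infinitely many linearly disjoint such fields $L$ with group $G$.
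\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $G$ be a finite direct product of groups from Theorem \ref{thm:Q}. Choose linearly disjoint fields as in that theorem, one for each factor, and let $L$ be their compositum. Then $\Gal(L/\qq)=G$, and $L$ embeds into $K_\ell$ for every $\ell$. Let $d_0$ be the product of the odd primes ramified in $L$.

Let $d\equiv1\bmod4$ be a positive squarefree multiple of $d_0$, and put $E=\qq(\sqrt{-d})$. For every $\ell\mid2d_0$ we have $E\cdot\qq_\ell^{ur}=K_\ell$, so $LE/E$ is unramified above $\ell$. All other primes are already unramified in $L$, and $E$ has no real place. Since $G$ is perfect, $L\cap E=\qq$, and so $\Gal(LE/E)=G$.

These $d$ have positive density among the squarefree integers. Quotients of $G$ are realized by subextensions.
\end{proof}

\begin{remark}
K\"onig, Neftin and Sonn \cite[Question 2]{KNS} ask, in particular, whether every group generated by involutions has a \emph{tame} realization over $\qq$ with ramification indices at most $2$. For our groups, Theorem \ref{thm:Q} gives this except for tameness at $2$. The exception comes from the character $\kappa$ in Proposition \ref{prop:conv}, and it is the reason for the condition $d\equiv1\bmod4$.
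\end{remark}

\end{document}
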